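\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MMSE}{\mathrm{MMSE}}
\newcommand{\GOE}{\mathrm{GOE}}

\title{Iterated Spectral Methods Beat Low-Degree Polynomials\\ in Spiked Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The outlying eigenvector of a rank-one spiked GOE matrix can be approximated by polynomials of degree about $\log(n)/(2\log\lambda)$. Results of this kind support the use of degree-$O(\log n)$ polynomials as a model of polynomial time. We prove that this model gives wrong answers already at rank two. Let $Y=\sum_{a\le r}\lambda_av_av_a^\top+X$, where the spikes have i.i.d.\ rows and $X$ is GOE. We show that if each spike becomes visible only after the previous one has been found, then the degrees of the successive steps multiply: no polynomial in the entries of $Y$ of degree $c(\log n)^r$ estimates the last spike nontrivially. In rank-two sparse PCA with a shared support, PCA followed by thresholding and a second PCA recovers the weak spike almost perfectly, while all polynomials of degree $c(\log n)^2$ fail. For every fixed $r$, we give a fixed rank-$r$ model that is solved in polynomial time and has critical degree $\Theta((\log n)^r)$. For $r\asymp\log n/\log\log n$, a peeling algorithm recovers the last spike exactly, while all polynomials of degree $n^{1/60}$ fail. The lower bound comes from a multiscale form of the cumulant method, which remains effective in the presence of spikes above the spectral threshold.
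\end{abstract}

\tableofcontents

\section{Introduction}

Given an $n\times n$ GOE matrix with $r$ spikes, we ask how large the degree of a polynomial in its entries must be in order to estimate one of the spikes. For a single spike of strength $\lambda>1$ with a Gaussian prior, Zhang \cite{Zhang} showed that the answer is $\log(n)/(2\log\lambda)$, the matching lower bound for arbitrary polynomials coming from Sohn and Wein \cite{SohnWein}. One eigenvector computation thus costs logarithmic degree.

Many algorithms compute an eigenvector, use it to modify the matrix, and compute another. The running times of the two steps add, whereas the degrees of their obvious polynomial implementations multiply. The question is whether some other polynomial avoids this multiplication. If none does, then low degree fails to capture spectral methods in the very models for which it was designed.

We show that the multiplication is unavoidable.
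\begin{itemize}
\item For a general class of priors, in which the $a$-th spike is below the spectral threshold until the $(a-1)$-th is known, we prove a degree lower bound that is a product of $r$ logarithmic factors, with explicit constants (Theorem~\ref{thm:lower}). For $r=1$ it is the threshold $\log(n)/(2\log\lambda)$.
\item In rank-two sparse PCA with $\lambda_1>1>\lambda_2$ and a small constant sparsity, polynomials of degree $c(\log n)^2$ learn nothing about the second spike. Two eigenvector computations recover it almost perfectly (Theorem~\ref{thm:sparse}).
\item For $r$ clusters of geometrically decreasing size, the critical degree is of order exactly $(\log n)^r$, although the problem is solved in polynomial time (Theorem~\ref{thm:fixed}). So no fixed power of $\log n$ is a safe proxy for polynomial time, even among spiked GOE models with fixed rank, prior and signal strengths.
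\item If $r$ grows like $\log n/\log\log n$, then polynomial time beats degree $n^{1/60}$ (Theorem~\ref{thm:growing}).
\end{itemize}
We now describe how these results relate to earlier work.

\paragraph{Low-degree polynomials.}
The low-degree framework was developed for testing \cite{HopkinsSteurer,Hopkins} and extended to estimation by Schramm and Wein \cite{SchrammWein}; see \cite{Wein} for a survey. Failure of polynomials of superlogarithmic degree is read as evidence against polynomial time, and failure at degree $n^\delta$ as evidence against time $\exp(n^{\delta-o(1)})$ \cite[Section 1]{SohnWein}. The spiked Wigner model has been the main test of this reading. In rank one, Montanari and Wein \cite{MontanariWein} proved that constant-degree polynomials and approximate message passing (AMP) reach the same error when the prior has nonzero mean, and Li \cite{Li} extended the lower bound to polynomially growing degree. Most recently, Fu, Jones, Sohn and Wein \cite{FJSW} proved that degree $o(n)$ cannot beat AMP under a stability condition, and that AMP is captured by logarithmic degree. Theorem~\ref{thm:sparse} shows that logarithmic degree stops capturing efficient algorithms when a second spike is added.

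\paragraph{Known limits of the heuristic.}
Counterexamples to low-degree predictions for testing have been constructed in \cite{HolmgrenWein,BHJK}; see also \cite{ChenLi} on tests that use eigenvectors, and \cite[Section 1]{Zhang} for further references. For estimation, the closest precedent is broadcasting on trees, where belief propagation can beat polynomials of high degree \cite{KoehlerMossel,HuangMossel}. Our examples are spiked GOE matrices with i.i.d.\ bounded priors, and the winning algorithms are spectral. To our knowledge, no such separation was known in this class for fixed parameters.

\paragraph{Sequential recovery.}
Neither the examples nor the idea of recovering structure in stages is new. A shared support is a standard assumption in sparse PCA \cite{CaiMaWu}. Removing large clusters in order to expose small ones goes back at least to Ailon, Chen and Xu \cite{AilonChenXu}. Troiani et al.\ \cite{Troiani} describe how AMP learns the directions of a multi-index model one after another. Our contribution is to determine what this sequential structure costs in degree.

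\paragraph{Cumulant bounds.}
Our starting point is the cumulant bound of \cite{SchrammWein}. Sohn and Wein \cite{SohnWein} showed how to evaluate it sharply for spiked matrices, where long paths dominate, and conditioning on latent variables was used to bound cumulants in \cite{EGV}. A spike above the spectral threshold makes the cumulant bound diverge at degree $O(\log n)$, whichever spike is being estimated. The new step here is to apply the bound one spike at a time and to stop part of the expansion at each stage.

\section{Setup and preliminaries}

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_2$ for the $L^2$ norm of a random variable. For a symmetric matrix $A$, $u_k(A)$ is a unit eigenvector for its $k$-th largest eigenvalue. Limits are taken as $n\to\infty$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $\exp(-n^c)$ for some $c>0$ and all large $n$.

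\subsection{Spiked GOE of rank $r$}

A matrix $X\sim\GOE(n)$ is symmetric, with independent centered Gaussian entries of variance $1/n$ above the diagonal and $2/n$ on it. Let $\xi=(\xi_1,\dots,\xi_r)$ be a random vector such that
\begin{equation}\label{eq:prior}
|\xi_a|\le B,\qquad \E\xi_a^2=1,\qquad \E[\xi_a\mid\xi_1,\dots,\xi_{a-1}]=0\qquad(1\le a\le r).
\end{equation}
The last condition holds whenever the law of $\xi$ is invariant under changing the sign of any one coordinate. Let the \emph{rows} $x_1,\dots,x_n$ be i.i.d.\ copies of $\xi$, independent of $X$, and put $v_a=n^{-1/2}(x_{1,a},\dots,x_{n,a})^\top$. For $\lambda_1,\dots,\lambda_r>0$ we observe
\begin{equation}\label{eq:model}
Y=M+X,\qquad M=\sum_{a=1}^r\lambda_av_av_a^\top .
\end{equation}
The goal is to estimate the last spike. The degree-$d$ minimum mean squared error is
\[
\MMSE_{n,d}=\inf_{\widehat P}\ \E\|\widehat P(Y)-v_rv_r^\top\|_F^2 ,
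\]
where each entry of $\widehat P$ is an arbitrary polynomial of degree at most $d$ in the entries of $Y$. The estimator $\widehat P=0$ has error at most $1+B^2/n$. So $\MMSE_{n,d}\to1$ means that degree $d$ achieves nothing.

\subsection{Conditional signal strengths}

For $0\le b<a$, define
\[
\Lambda_{a|b}=\lambda_a^2\,\E\Big[\E[\xi_a^2\mid\xi_1,\dots,\xi_b]^2\Big],
\]
and set $\Lambda_{1|-1}=0$. Then $\Lambda_{a|0}=\lambda_a^2$, and $\Lambda_{a|b}$ is nondecreasing in $b$. This is the signal-to-noise ratio of spike $a$ for an observer who knows the first $b$ spikes, with critical value $1$. For example, if the first $b$ spikes reveal only that $v_a$ lives on a set of $\rho n$ coordinates, then $\Lambda_{a|b}=\lambda_a^2/\rho$.

We consider models with $\Lambda_{a|a-2}<1$ for all $a$. In words, spike $a$ remains subcritical until spike $a-1$ is revealed. There are then numbers $\theta_1,\dots,\theta_r\in(0,1)$ with
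\begin{equation}\label{eq:theta}
(1-\theta_a)\Lambda_{a|a-2}+\theta_a\Lambda_{a|a-1}\le1\qquad(1\le a\le r).
\end{equation}
When $\lambda_1>1$, one may take $\theta_1=\lambda_1^{-2}$.

\section{Main results}

\subsection{Results for general priors}

Our first result is non-asymptotic, so all parameters may depend on $n$. It is proved in Section~\ref{sec:lower}.

\begin{theorem}[Degrees multiply]\label{thm:lower}
Assume \eqref{eq:prior} and \eqref{eq:theta}, and let $\eps\in(0,1)$ and $d\ge1$. Put $\bar\lambda=\max\{1,\lambda_1,\dots,\lambda_r\}$ and $K=400^r(4rdB\bar\lambda)^{15}$. If $K\le n/2$ and
\begin{equation}\label{eq:degree}
d\le2\prod_{a=1}^r\frac{(1-\eps)\log(n/K)}{2\log(1/\theta_a)},
\end{equation}
then
\[
\MMSE_{n,d}\ge1-\frac1n-2r^2\Big(\frac Kn\Big)^{\eps}.
\]
\end{theorem}

\begin{remark}[Fixed parameters]\label{rk:fixed}
Suppose that $r$, the prior and the $\lambda_a$ do not depend on $n$. For polylogarithmic $d$ we have $K=n^{o(1)}$. Hence, for every fixed $\delta>0$, $\MMSE_{n,d}\to1$ whenever
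\[
d\le(1-\delta)\,\frac{(\log n)^r}{2^{r-1}\prod_{a=1}^r\log(1/\theta_a)} .
\]
For $r=1$ and $\lambda_1>1$, this is the threshold $\log(n)/(2\log\lambda_1)$ of \cite{SohnWein,Zhang}.
\end{remark}

\paragraph{Proof overview.}
Informally, a polynomial is a combination of graphs whose edges are entries of $Y$. To correlate with $x_{1,r}x_{2,r}$, it needs a path from vertex $1$ to vertex $2$ that gains a factor $n$. A bare path is subcritical and gains nothing. It gains a constant factor at each vertex where it looks up the value of spike $r-1$, so it needs of order $\log n$ lookups. Since the prior is centered, graphs with leaves are useless, and the lookups must be made through further paths. Every two lookups then cost another factor $n$, which must be regained by looking up spike $r-2$, and so on.

The proof follows this picture on the dual side. We first write the cumulant certificate of \cite{SchrammWein} conditionally on the first $r-1$ spikes, and we split it according to how many coordinates of spike $r-1$ it involves. The part that involves few coordinates is small, and we keep it as it is. Only the remaining part is expanded further, now conditionally on the first $r-2$ spikes. That part is supported on graphs with many branch points, so it carries a high power of $1/n$. This power pays for the next round.

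\subsection{Results for sparse PCA}

Let $r=2$ and fix $\rho\in(0,1)$. The two spikes share a support:
\begin{equation}\label{eq:sparse}
\xi_1=\frac{\beta\,\epsilon}{\sqrt\rho},\qquad\xi_2=\frac{\beta\,\epsilon'}{\sqrt\rho},
\end{equation}
where $\beta\sim\mathrm{Bernoulli}(\rho)$ and the uniform signs $\epsilon,\epsilon'$ are independent. For $J\subset[n]$, let $Y_J$ be $Y$ with all rows and columns outside $J$ set to zero. Consider the estimator
\begin{equation}\label{eq:twostep}
\widehat J=\{i:\sqrt n\,|u_1(Y)_i|\ge\rho^{-1/4}\},\qquad\widehat v=u_2(Y_{\widehat J}).
\end{equation}

\begin{theorem}[Rank-two sparse PCA]\label{thm:sparse}
Fix any $\lambda_1>1>\lambda_2>0$. There are constants $\rho_0,C>0$, depending only on $\lambda_1$ and $\lambda_2$, such that the following hold for every fixed $\rho\in(0,\rho_0)$.
\begin{enumerate}
\item Let $\theta=\dfrac{\rho(1-\lambda_2^2)}{(1-\rho)\lambda_2^2}$ and fix $\delta>0$. If $d\le\dfrac{(1-\delta)(\log n)^2}{4\log(\lambda_1)\log(1/\theta)}$, then $\MMSE_{n,d}\to1$.
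\item With probability $1-o(1)$, $\|\widehat v\widehat v^\top-v_2v_2^\top\|_F^2\le C\rho\log(1/\rho)$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:sparse}.

\begin{remark}[A misplaced phase transition]
Logarithmic degree declares the second spike unrecoverable for every $\lambda_2<1$. In fact it can be recovered for arbitrarily small $\lambda_2$, once $\rho$ is small enough. No parameter is fine-tuned. In particular, the separation survives a small constant amount of additional GOE noise, which only rescales $\lambda_1$ and $\lambda_2$.
\end{remark}

\subsection{Results for clusters of decreasing size}

Given $r$ and $\lambda\ge1$, put
\[
\rho=\frac1{2\lambda^2},\qquad p_a=(1-\rho)\rho^{a-1}\quad(1\le a\le r).
\]
Each index $i$ has a uniform sign $\epsilon_i$ and an independent type $\tau_i$. The type equals $a$ with probability $p_a$, and equals $\infty$ with the remaining probability $\rho^r$. The \emph{cluster model} is \eqref{eq:model} with
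\begin{equation}\label{eq:cluster}
x_{i,a}=\frac{\epsilon_i\one\{\tau_i=a\}}{\sqrt{p_a}},\qquad\lambda_a=\lambda\sqrt{p_a}.
\end{equation}
The spikes have disjoint supports, and all but the first are below the spectral threshold. Deleting the first $a-1$ clusters shrinks the noise enough to expose cluster $a$.

\begin{theorem}[Fixed rank]\label{thm:fixed}
For every $r\ge1$ there is a constant $C_r$ such that the following hold in the cluster model, for every fixed $\lambda\ge C_r$.
\begin{enumerate}
\item If $d\le\Big(\dfrac{\log n}{3\log(2\lambda^2)}\Big)^r$, then $\MMSE_{n,d}\to1$.
\item If $d\ge C_r(\log n)^r$, then $\limsup\MMSE_{n,d}\le C_r/\lambda^2$.
\item A randomized polynomial-time algorithm has mean squared error at most $C_r/\lambda^2+o(1)$.
\end{enumerate}
\end{theorem}

Item 2 shows that the exponent $r$ in Theorem~\ref{thm:lower} cannot be increased. It also shows that squared loss is not by itself the obstacle: polynomials succeed under this loss as soon as their degree is large enough.

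\begin{theorem}[Growing rank]\label{thm:growing}
Consider the cluster model with $\lambda=(\log n)^2$ and $r=\lfloor\log n/(50\log\log n)\rfloor$.
\begin{enumerate}
\item If $d\le n^{1/60}$, then $\MMSE_{n,d}\to1$.
\item A randomized polynomial-time algorithm, consisting of $r$ top-eigenvector computations and $r$ thresholding steps, outputs $\pm v_r$ exactly with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

Both theorems are proved in Section~\ref{sec:cluster}. We have not optimized the exponent $1/60$.

\section{Discussion and future directions}

Our results show that the degree of an estimation problem reflects the number of adaptive stages needed to solve it, and not only its running time. We close with three points that they leave open.

\paragraph{Testing.}
The results concern estimation. They do not refute the formal conjecture of \cite{Hopkins} on testing against a product measure, because in all our examples the first spike is easy to detect. We have not analyzed tests for the presence of the last spike.

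\paragraph{Sharp constants.}
For $r\ge2$ our upper and lower bounds match only up to a constant factor, and we prove the upper bound only for the cluster model. The lower bound lets each lookup return a coordinate of the previous spike exactly, whereas a polynomial sees a noisy version of it. We therefore do not expect the constant in Remark~\ref{rk:fixed} to be sharp.

\paragraph{Repairing the heuristic.}
A lower bound at degree $n^c$ still excludes every bounded number of logarithmic-degree stages. It is natural to ask whether $(\log n)^r$ is the most that polynomial time can cost at fixed rank $r$, away from critical parameter values. When the rank grows, Theorem~\ref{thm:growing} suggests that low-degree predictions should be made conditionally on everything that is already recoverable.

\section{Proofs for general priors}\label{sec:lower}

Write $\sqrt n\,Y=S+W$, where $W=\sqrt n\,X$ and $S_{ij}=n^{-1/2}\sum_a\lambda_ax_{i,a}x_{j,a}$. We regard polynomials as functions of $(S_{ij}+W_{ij})_{i\le j}$. A multi-index $\alpha=(\alpha_{ij})_{i\le j}$ is identified with a multigraph on $[n]$ with $|\alpha|$ edges. A loop contributes two to the degree of its vertex. Vertices $1$ and $2$ are the \emph{roots}.

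Let $\cF_a=\sigma(x_{i,b}:i\le n,\ b\le a)$. Let $\E_i^a$ average over row $i$ conditionally on its first $a$ coordinates, so that $\E[\,\cdot\mid\cF_a]=\prod_i\E_i^a$ on functions of the rows. For $a\ge1$ and $I\subset[n]$, put
\[
\Delta_I^a=\prod_{i\in I}(\E_i^a-\E_i^{a-1})\prod_{i\notin I}\E_i^{a-1}.
\]
For fixed $a$, these are mutually orthogonal projections in $L^2$ that sum to $\E[\,\cdot\mid\cF_a]$. If $F$ does not depend on row $i$, then $\Delta_I^aF=0$ whenever $i\in I$.

Let $F=\sum_\alpha F_\alpha t^\alpha/\alpha!$ be a formal power series in $t=(t_{ij})_{i\le j}$, whose coefficients are bounded functions of the rows. Linear operators act on such series coefficientwise. For a polynomial $f$ of degree at most $d$, define
\[
\langle F,f\rangle=\sum_\alpha\frac1{\alpha!}\E\big[F_\alpha\,(\partial^\alpha f)(S+W)\big],\qquad
\|F\|_{(d)}^2=\sum_{|\alpha|\le d}\frac{\E F_\alpha^2}{\alpha!},\qquad
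\cT_aF=\frac{\E[Fe^{t\cdot S}\mid\cF_{a-1}]}{\E[e^{t\cdot S}\mid\cF_{a-1}]}.
\]
The last denominator has constant term $1$, so it is invertible.

\begin{lemma}\label{lem:dual}
We have $|\langle F,f\rangle|\le\|F\|_{(d)}\|f(S+W)\|_2$ and $\langle\cT_aF,f\rangle=\langle F,f\rangle$.
\end{lemma}

\begin{proof}
Gaussian integration by parts gives
\[
\langle F,f\rangle=\E\Big[f(S+W)\sum_{|\alpha|\le d}\frac{F_\alpha h_\alpha(W)}{\alpha!}\Big],
\]
where the $h_\alpha$ are products of Hermite polynomials. They are orthogonal, and $\E h_\alpha^2\le\alpha!$ because each $W_{ij}$ has variance at least $1$. Since $W$ is independent of the rows, Cauchy--Schwarz gives the first claim.

Let $\bar f(s)=\E f(s+W)$. By Taylor's formula, $\langle F,f\rangle=\E[(F(\partial)e^{S\cdot\partial}\bar f)(0)]$. Thus $\langle F,f\rangle$ depends on $F$ only through the series $\E[Fe^{t\cdot S}]$. By the tower property, this series is unchanged when $F$ is replaced by $\cT_aF$.
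\end{proof}

Fix real numbers $m_1,\dots,m_{r-1}>0$, to be chosen later. Start from the constant series $H_r=x_{1,r}x_{2,r}$. For $a=r,r-1,\dots,1$, define
\begin{equation}\label{eq:rec}
U_a=\cT_aH_a,\qquad H_{a-1}=\sum_{|I|>m_{a-1}}\Delta_I^{a-1}U_a,\qquad L_a=\sum_{|I|\le m_{a-1}}\Delta_I^{a-1}U_a,
\end{equation}
except that at the last step we set $H_0=0$ and $L_1=U_1$. Since $U_a$ is $\cF_{a-1}$-measurable, $U_a=H_{a-1}+L_a$. By Lemma~\ref{lem:dual},
\begin{equation}\label{eq:sum}
\big|\E[x_{1,r}x_{2,r}f(S+W)]\big|=\Big|\sum_{a=1}^r\langle L_a,f\rangle\Big|\le\|f(S+W)\|_2\sum_{a=1}^r\|L_a\|_{(d)} .
\end{equation}

To compute coefficients, we color the edges. A \emph{colored graph} $E$ is a finite set of edges, each with two endpoints in $[n]$ and a color in $[r]$. Loops and parallel edges are allowed. Let $V(E)$ consist of the roots and all endpoints. For an edge $e$ with endpoints $i,j$ and color $b$, put $S_e=n^{-1/2}\lambda_bx_{i,b}x_{j,b}$.

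Run the recursion \eqref{eq:rec} with $\sum_{e\in E}t_eS_e$ in place of $t\cdot S$, and call the resulting series $U_a^E$ and $H_a^E$. Let $U_a[E]$ be the coefficient of $\prod_{e\in E}t_e$ in $U_a^E$. The recursion commutes with linear substitutions of the variables. So, by the chain rule,
\begin{equation}\label{eq:color}
(U_a)_\alpha=\sum_EU_a[E],
\end{equation}
where $E$ runs over the $r^{|\alpha|}$ ways of coloring the edges of $\alpha$.

\begin{lemma}\label{lem:graph}
The following hold for every colored graph $E$ and every $a\in[r]$.
\begin{enumerate}
\item The series $U_a^E$ depends only on the rows in $V(E)$, and it is unchanged if edges of color less than $a$ are deleted. It vanishes if a root has degree zero. It also vanishes if $a<r$ and $|V(E)|\le m_a$.
\item We have $U_a[E]=0$ if $E$ has any of the following: a nonempty component containing no root; a non-root vertex of degree one; a non-root vertex of degree two whose edges have different colors.
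\item Let $i$ be a non-root vertex of degree two, with distinct edges $e,e'$ of the same color $b$. Let $\bar E$ be obtained by merging $e$ and $e'$ into one edge $\bar e$ of color $b$, which removes $i$. Then
\[
U_a[E]=n^{-1/2}\lambda_b\,\E[x_{i,b}^2\mid\cF_{a-1}]\cdot U_a[\bar E].
\]
\item If $E$ has $k\ge1$ edges and $|V(E)|=s$, then
\[
|U_a[E]|\le B^2(2\cdot3^s)^r\big(4k\bar\lambda B^2/\sqrt n\big)^k .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Item 1.} Use downward induction on $a$. Neither $\cT_a$ nor $\Delta_I^a$ introduces dependence on rows outside $V(E)$. If $e$ has color less than $a$, then $H_a^E$ does not involve $t_e$. Also $e^{t_eS_e}$ is $\cF_{a-1}$-measurable, so it cancels in $\cT_a$. If a root has degree zero, then $U_r^E=0$ by \eqref{eq:prior}, and hence all later series vanish. If $a<r$ and $|V(E)|\le m_a$, then every $I$ with $|I|>m_a$ contains a row on which $U_{a+1}^E$ does not depend. So $H_a^E=0$.

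For items 2 and 3, we compute modulo the squares $t_e^2$. The exponential then becomes $\prod_e(1+t_eS_e)$. By \eqref{eq:prior},
\begin{equation}\label{eq:mart}
\E_i^{a-1}x_{i,b}=0\quad\text{and}\quad\E_i^{a-1}[x_{i,b}x_{i,b'}]=0\qquad\text{for distinct }b,b'\ge a .
\end{equation}

\emph{Item 2.} In the first case, let $E'$ and $V'$ be the edges and vertices of the component. In the other two cases, let $V'$ be the offending vertex and $E'$ its edges. We show by downward induction that $U_a^E=U_a^{E\setminus E'}$, which implies the claim.

By the induction hypothesis (or trivially, if $a=r$), $H_a^E=H_a^{E\setminus E'}$, and this series does not depend on the rows in $V'$. In the ratio defining $\cT_aH_a^E$, cancel the factors $1+t_eS_e$ with $e\in E'$ of color less than $a$. Then apply $\E_i^{a-1}$ for all $i\in V'$ to the product of the remaining factors from $E'$. In the first case, this gives the same $\cF_{a-1}$-measurable invertible factor in the numerator and the denominator. In the other two cases, it gives $1$, by \eqref{eq:mart}.

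\emph{Item 3.} Put $\gamma_c=n^{-1/2}\lambda_b\E[x_{i,b}^2\mid\cF_c]$, which is a function of row $i$. We show by downward induction that $U_a^E$ is obtained from $U_a^{\bar E}$ by the substitution
\begin{equation}\label{eq:subst}
t_{\bar e}\mapsto\gamma_{a-1}t_et_{e'}.
\end{equation}
For $a>b$, neither series involves these edges, by item 1. Let $a\le b$. We claim that $H_a^E$ is obtained from $H_a^{\bar E}$ by \eqref{eq:subst}, up to an additional term
\begin{equation}\label{eq:extra}
t_et_{e'}(\gamma_a-\gamma_{a-1})F',
\end{equation}
where $F'$ does not depend on row $i$.

For $a=r$ this holds with $F'=0$. For $a<r$, write $U_{a+1}^{\bar E}=F_0+t_{\bar e}F_1$, where $F_0$ and $F_1$ do not depend on row $i$. By induction,
\[
U_{a+1}^E=F_0+t_et_{e'}\gamma_{a-1}F_1+t_et_{e'}(\gamma_a-\gamma_{a-1})F_1 .
\]
Each $\Delta_I^a$ commutes with multiplication by the $\cF_{a-1}$-measurable function $\gamma_{a-1}$. It maps $(\gamma_a-\gamma_{a-1})F_1$ to $(\gamma_a-\gamma_{a-1})\Delta^a_{I\setminus\{i\}}F_1$ if $i\in I$, and to zero otherwise. This proves the claim.

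Now multiply $H_a^E$ by the product over all edges, and apply $\E_i^{a-1}$. The term \eqref{eq:extra} already contains $t_et_{e'}$, so it picks up neither $S_e$ nor $S_{e'}$. It therefore averages to zero. For the other terms, and for the denominator, \eqref{eq:mart} gives
\[
\E_i^{a-1}\big[(1+t_eS_e)(1+t_{e'}S_{e'})\big]=1+\gamma_{a-1}t_et_{e'}S_{\bar e}.
\]
So both the numerator and the denominator of $\cT_aH_a^E$ arise from those for $\bar E$ by \eqref{eq:subst}. The substitution is a ring homomorphism, since $(t_et_{e'})^2=0$. This completes the induction.

\emph{Item 4.} Regard the $t_e$ as complex numbers with $|t_e|\le\sqrt n/(4k\bar\lambda B^2)$. Then $|\sum_et_eS_e|\le1/4$. On this polydisc, each $\cT_a$ multiplies the supremum norm by at most $e^{1/4}/(2-e^{1/4})\le2$. On functions of $s$ rows, a sum of distinct operators $\Delta_I^a$ multiplies it by at most $\sum_{j}\binom sj2^j=3^s$. Hence $U_a^E$ is analytic in the polydisc and bounded by $B^2(2\cdot3^s)^r$. Cauchy's estimate finishes the proof.
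\end{proof}

\begin{lemma}\label{lem:norm}
Suppose that $K\le n/2$. Set $m_r=2$, and let $m_0\ge d$. Then for every $a\in[r]$,
\[
\|L_a\|_{(d)}^2\le2\,\theta_a^{-m_{a-1}}\Big(\frac Kn\Big)^{\max\{1,\,m_a/2\}} .
\]
\end{lemma}

\begin{proof}
\emph{Reduction to kernels.} Let $|\alpha|\le d$ and $(U_a)_\alpha\ne0$. By Lemma~\ref{lem:graph}, both roots have positive degree in $\alpha$, every other vertex has degree at least two, and every component contains a root. Suppress all non-root vertices of degree two, and call the result the \emph{kernel}. Let it have $k$ edges and $j$ non-root vertices, and put $c=k-j$.

There are $|\alpha|-k$ suppressed vertices, so $\alpha$ has $|\alpha|-c$ non-root vertices. Counting degrees in the kernel gives $2k\ge3j+2$. Consequently,
\begin{equation}\label{eq:kernel}
c\ge1,\qquad s:=j+2\le2c,\qquad k\le\min\{3c-2,d\}.
\end{equation}

By items 1 and 2 of Lemma~\ref{lem:graph}, a coloring contributes to \eqref{eq:color} only if it uses colors at least $a$ and is constant along each suppressed path. There are at most $r^k$ such colorings. For each of them, item 3 gives
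\begin{equation}\label{eq:factor}
U_a[E]=U_a[\ker E]\prod_{i\text{ suppressed}}n^{-1/2}\lambda_{b(i)}\E[x_{i,b(i)}^2\mid\cF_{a-1}],
\end{equation}
where $\ker E$ is the colored kernel and $b(i)\ge a$ is the color at $i$. The factors in \eqref{eq:factor} depend on disjoint sets of rows. If $a<r$, then item 1 applied to the kernel forces $s>m_a$. In all cases, therefore, $c\ge\max\{1,m_a/2\}$.

\emph{The size of one coefficient.} Suppose first that $a\ge2$. For $\cF_{a-1}$-measurable $F$, define
\[
\|F\|_*^2=\sum_I\theta_a^{|I|}\|\Delta_I^{a-1}F\|_2^2 .
\]
This norm is at most $\|F\|_2$, and it is multiplicative over functions of disjoint sets of rows. Moreover,
\[
\|(L_a)_\alpha\|_2^2\le\theta_a^{-m_{a-1}}\|(U_a)_\alpha\|_*^2 .
\]
A suppressed vertex of color $b\ge a$ satisfies
\[
\big\|\lambda_b\E[x_{i,b}^2\mid\cF_{a-1}]\big\|_*^2=(1-\theta_a)\Lambda_{b|a-2}+\theta_a\Lambda_{b|a-1}\le1 .
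\]
For $b=a$, this is \eqref{eq:theta}. For $b>a$, it follows from $\Lambda_{b|a-2}\le\Lambda_{b|a-1}\le\Lambda_{b|b-2}\le1$, where the last inequality is a consequence of \eqref{eq:theta} and monotonicity.

If $a=1$, all factors in \eqref{eq:factor} are deterministic. Each suppressed vertex contributes $n^{-1/2}\lambda_b\le n^{-1/2}\theta_1^{-1/2}$, and there are at most $d\le m_0$ of them.

In both cases, we bound the kernel factor by item 4 of Lemma~\ref{lem:graph} and sum over colorings. Using \eqref{eq:kernel},
\begin{equation}\label{eq:coef}
\|(L_a)_\alpha\|_2
\le\theta_a^{-m_{a-1}/2}\,r^kB^2(2\cdot3^s)^r(4k\bar\lambda B^2)^k\,n^{-|\alpha|/2}
\le\theta_a^{-m_{a-1}/2}\big[18^r(4rd\bar\lambda B^2)^3\big]^c\,n^{-|\alpha|/2}.
\end{equation}

\emph{Counting graphs.} Fix $c$. There are at most $2d$ choices for $j$. Each of the $k\le3c-2$ kernel edges is described by two endpoints among $j+2\le2d$ vertices, and by a path length at most $d$. So there are at most $2d(4d^3)^{3c-2}\le(4d^3)^{3c}$ shapes. Each shape has at most $n^{|\alpha|-c}$ labelings.

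By \eqref{eq:coef} and $\alpha!\ge1$, the graphs with a given $c$ contribute at most
\[
\theta_a^{-m_{a-1}}\big[324^r(4rd\bar\lambda B^2)^6(4d^3)^3/n\big]^c\le\theta_a^{-m_{a-1}}(K/n)^c
\]
to $\|L_a\|_{(d)}^2$. Summing over $c\ge\max\{1,m_a/2\}$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Starting from $m_r=2$, choose
\[
m_{a-1}=m_a\cdot\frac{(1-\eps)\log(n/K)}{2\log(1/\theta_a)}\qquad(a=r,\dots,1).
\]
Then \eqref{eq:degree} says that $d\le m_0$. Since $\theta_a^{-m_{a-1}}=(n/K)^{(1-\eps)m_a/2}$, Lemma~\ref{lem:norm} gives $\|L_a\|_{(d)}^2\le2(K/n)^\eps$ for every $a$.

By \eqref{eq:sum} and $\E(x_{1,r}x_{2,r})^2=1$, every polynomial $f$ of degree at most $d$ satisfies
\[
\E(f-x_{1,r}x_{2,r})^2\ge1-2r^2(K/n)^\eps .
\]
By symmetry, the same bound holds for each of the $n(n-1)$ off-diagonal entries of $nv_rv_r^\top$. Summing over these entries and dividing by $n^2$ proves the theorem.
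\end{proof}

\section{Proofs for sparse PCA}\label{sec:sparse}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
\emph{Item 1.} The prior \eqref{eq:sparse} satisfies \eqref{eq:prior}, with $\Lambda_{2|0}=\lambda_2^2$ and $\Lambda_{2|1}=\lambda_2^2/\rho$. For $\rho<\lambda_2^2$, we have $\theta\in(0,1)$, and \eqref{eq:theta} holds with $\theta_1=\lambda_1^{-2}$ and $\theta_2=\theta$. Now apply Remark~\ref{rk:fixed}.

\emph{Item 2.} All statements below hold with probability $1-o(1)$. Condition on the rows, and let $J$ be the common support. Then $|J|=(\rho+o(1))n$, and $v_1,v_2$ are within $o(1)$ of an orthonormal pair. Replacing them by this pair changes $Y$ by $o(1)$ in operator norm. By Propositions~\ref{prop:bbp} and~\ref{prop:dk}, it changes $u_1(Y)$ by $o(1)$, up to sign.

After the replacement, the law of $Y$ is invariant under rotations fixing the pair. So the component of $u_1(Y)$ orthogonal to the pair has a uniformly random direction. Put $\omega=\sqrt{1-\lambda_1^{-2}}$. By Proposition~\ref{prop:bbp}, with a suitable choice of sign and on an enlarged probability space,
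\[
\sqrt n\,u_1(Y)_i=\omega x_{i,1}+\sqrt{1-\omega^2}\,g_i+\delta_i,\qquad\sum_i\delta_i^2=o(n),
\]
where the $g_i$ are i.i.d.\ standard Gaussians.

Let $h=\rho^{-1/4}$, and take $\rho$ so small that $\omega\rho^{-1/2}\ge2h$. An index can lie in $J\triangle\widehat J$ only if $|g_i|\ge h/2$ or $|\delta_i|\ge h/2$. Hence, for small $\rho$,
\[
|J\triangle\widehat J|\le\big(2e^{-h^2/8}+o(1)\big)n\le\rho^2n .
\]
It follows that $|\widehat J|\le2\rho n$. It also follows that each $v_a$ has squared norm at most $\rho$ outside $\widehat J$.

We can write $X=(G+G^\top)/\sqrt2$, where $G$ has i.i.d.\ $\cN(0,1/n)$ entries. There are at most $\exp(C\rho n\log(1/\rho))$ sets $J'$ of size at most $2\rho n$. By Proposition~\ref{prop:gauss} and a union bound, all of them satisfy $\|X_{J'}\|\le C\sqrt{\rho\log(1/\rho)}$. Therefore
\[
\|Y_{\widehat J}-M\|\le C\sqrt{\rho\log(1/\rho)}.
\]
The second eigenvalue of $M$ is separated from the others by $\min\{\lambda_1-\lambda_2,\lambda_2\}-o(1)$, and its eigenvector is within $o(1)$ of $\pm v_2$. Proposition~\ref{prop:dk} completes the proof.
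\end{proof}

\section{Proofs for clusters of decreasing size}\label{sec:cluster}

The prior \eqref{eq:cluster} satisfies \eqref{eq:prior} with $B=\rho^{-r/2}$, since $p_a\ge\rho^r$. For $b<a$ we have $\E[x_{i,a}^2\mid\cF_b]=\rho^{-b}\one\{\tau_i>b\}$, and hence
\[
\Lambda_{a|b}=\lambda^2(1-\rho)\rho^{a-1-b}.
\]
Thus $\Lambda_{a|a-2}\le1/2$ and $\Lambda_{a|a-1}\le\lambda^2$. So \eqref{eq:theta} holds with
\begin{equation}\label{eq:thetacluster}
\theta_1=\dots=\theta_r=\frac1{2\lambda^2}.
\end{equation}

In the settings of both theorems, $np_a\ge n^{0.9}$ for large $n$. By Chernoff's bound, w.o.p.,
\begin{equation}\label{eq:typical}
\big|\|v_a\|^2-1\big|\le n^{-1/4}\quad\text{and}\quad|\{i:\tau_i\ge a\}|\le4np_a\qquad\text{for all }a\in[r].
\end{equation}
In analyzing the algorithms, we condition on rows satisfying \eqref{eq:typical}. We use the standard device of Gaussian cloning; see, e.g., \cite{BBH}.

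\begin{lemma}\label{lem:clone}
By adding independent Gaussian noise to $Y$, one can form matrices $Z_k=M+\sigma G_k$ for $1\le k\le2r$, where $\sigma=2\sqrt r$. The matrices $G_k$ are independent of each other and of the rows, and each has $n^2$ i.i.d.\ $\cN(0,1/n)$ entries.
\end{lemma}

\begin{proof}
Let $y\sim\cN(\mu,s^2)$, and let $g_1,\dots,g_N$ be i.i.d.\ $\cN(0,Ns^2)$, independent of $y$, with average $\bar g$. Then the variables $y+g_k-\bar g$ are i.i.d.\ $\cN(\mu,Ns^2)$. Apply this with $N=4r$ to each entry above the diagonal, to fill positions $(i,j)$ and $(j,i)$ of all $2r$ matrices. Apply it with $N=2r$ to each diagonal entry.
\end{proof}

Set $v_\infty=0$. By \eqref{eq:cluster}, for any matrix $Q$ with $n$ rows,
\begin{equation}\label{eq:row}
\frac{\sqrt n}{\lambda}\,e_i^\top Z_kQ=\epsilon_i\,v_{\tau_i}^\top Q+\frac\sigma\lambda\,g_i^\top Q ,
\end{equation}
where $g_1,\dots,g_n$, the rows of $\sqrt n\,G_k$, are independent standard Gaussian vectors.

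\subsection{Growing rank}

\begin{proof}[Proof of Theorem~\ref{thm:growing}]
\emph{Item 1.} It suffices to take $d=\lfloor n^{1/60}\rfloor$. We have $B\le n^{1/25+o(1)}$, and $400^r$, $r$ and $\bar\lambda$ are all $n^{o(1)}$. So $K\le n^{0.85+o(1)}$. Take $\eps=1/2$ and use \eqref{eq:thetacluster}. For large $n$, each factor in \eqref{eq:degree} is at least $\log n/(200\log\log n)$. The product is therefore at least $n^{1/50-o(1)}\ge d$, and Theorem~\ref{thm:lower} applies.

\emph{Item 2.} Start with $J_1=[n]$. For $a=1,\dots,r$, compute
\[
\widehat v=u_1\Big(\tfrac12(Z_{2a-1}+Z_{2a-1}^\top)_{J_a}\Big),\qquad
z=\frac{\sqrt n}\lambda Z_{2a}\widehat v,\qquad
J_{a+1}=\{i\in J_a:|z_i|\le1/2\}.
\]
After the last step, output the vector with entries $\operatorname{sign}(z_i)/\sqrt{np_r}$ on $J_r\setminus J_{r+1}$ and zero elsewhere.

Consider step $a$, run with the correct set $J_a=\{i:\tau_i\ge a\}$. On this set, the signal is $\lambda_av_av_a^\top$ plus a matrix of norm at most $2\sqrt\rho\,\lambda_a$. By \eqref{eq:typical} and Proposition~\ref{prop:gauss}, the noise has norm at most $6\sigma\sqrt{p_a}=6\sigma\lambda_a/\lambda$ w.o.p. Proposition~\ref{prop:dk} gives $\widehat v=\pm v_a+o(1)$, uniformly in $a$.

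Since $\widehat v$ is independent of $G_{2a}$, \eqref{eq:row} shows that
\[
z_i=\pm\epsilon_i\one\{\tau_i=a\}+o(1)+\cN(0,\sigma^2/\lambda^2),
\]
with the same sign $\pm$ for all $i$. Here $\sigma^2/\lambda^2\le(\log n)^{-3}$. With probability at least $1-n^{-2}$, step $a$ therefore identifies cluster $a$ exactly, and identifies its signs up to a global flip. In particular, $J_{a+1}$ is correct. A union bound over $a$ finishes the proof.
\end{proof}

\subsection{Fixed rank}

For the upper bound in Theorem~\ref{thm:fixed}, we replace both operations of the peeling algorithm by polynomials. We use the majority polynomials
\[
\phi_j(z)=\sum_{k=j}^{2j-1}\binom{2j-1}kz^k(1-z)^{2j-1-k}.
\]
They satisfy $\phi_j(1-z)=1-\phi_j(z)$. Bounding the sum term by term gives
\begin{equation}\label{eq:phi}
|\phi_j(z)-\iota|\le\big(4|z-\iota|(1+|z-\iota|)\big)^j\qquad(z\in\mathbb C,\ \iota\in\{0,1\}).
\end{equation}

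Thresholding must be done at constant degree, so it produces unbounded weights. In a symmetric matrix, large weights would create spurious eigenvalues. The next lemma shows that they do no harm for the non-symmetric matrices $G_k$. Its proof is a simple case of Gaussian conditioning, as in \cite{Bolthausen}.

\begin{lemma}\label{lem:power}
Let $G$ be an $n\times n$ matrix with i.i.d.\ $\cN(0,1/n)$ entries, and fix $\eta>0$. Let $\Omega$ be a deterministic diagonal matrix with $\|\Omega\|\le n^{1/20}$ and $\|\Omega\|_F\le\eta\sqrt n$, and let $y\in\R^n$ be deterministic. Then w.o.p., for all $k\ge0$,
\[
\|(\Omega G)^k\|\le\sqrt n\,(4\eta)^k\qquad\text{and}\qquad\|(\Omega G)^ky\|\le(4\eta)^k\|y\| .
\]
\end{lemma}

\begin{proof}
Let $\ell=\lceil\log_2n\rceil$ and $y_k=(\Omega G)^ky$. By Gram--Schmidt, choose orthonormal vectors $q_0,\dots,q_{\ell-1}$ such that $y_k\in\operatorname{span}(q_0,\dots,q_k)$ and $q_k$ is a function of $Gq_0,\dots,Gq_{k-1}$. Given these earlier products, $Gq_k$ is a fresh $\cN(0,I/n)$ vector. Hence $\Gamma=[Gq_0,\dots,Gq_{\ell-1}]$ has i.i.d.\ $\cN(0,1/n)$ entries.

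By Proposition~\ref{prop:gauss} with $t=n^{1/4}$, we have $\|\Omega\Gamma\|\le2\eta$ w.o.p. For $k<\ell$, we can write $y_{k+1}=\Omega\Gamma c$ with $\|c\|=\|y_k\|$. So $\|y_k\|\le(2\eta)^k\|y\|$ for all $k\le\ell$.

Applying this also to $e_1,\dots,e_n$ gives $\|(\Omega G)^k\|\le\sqrt n(2\eta)^k$ for $k\le\ell$. In particular, $\|(\Omega G)^\ell\|\le(4\eta)^\ell$. Both claims follow by writing $k$ as a multiple of $\ell$ plus a remainder.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Item 1 follows from Remark~\ref{rk:fixed} and \eqref{eq:thetacluster}. We prove items 2 and 3 together. Constants $C$, and those implicit in $O(\cdot)$, depend only on $r$. We take $\lambda$ large in terms of $r$, and then $n$ large in terms of $r$ and $\lambda$.

Let $j=r+1$ and $m=2\lceil\log_2n\rceil$. We define matrices $P_1,\dots,P_r$ in turn. At stage $a$, set
\begin{equation}\label{eq:construction}
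\begin{gathered}
Q=P_1+\dots+P_{a-1},\qquad
w_i=1-\phi_j\Big(\frac n{\lambda^2}\|e_i^\top Z_{2a-1}Q\|^2\Big),\qquad
\Omega=\operatorname{diag}(w),\\
T=\Omega Z_{2a}/\lambda_a,\qquad P_a=\phi_m(T)\,\Omega .
\end{gathered}
\end{equation}
At the first stage, $Q=0$ and $\Omega=I$. We prove by induction that w.o.p.
\begin{equation}\label{eq:induct}
\|P_a-v_av_a^\top\|_F\le C/\lambda .
\end{equation}

\emph{Step 1: the weights.} Condition on $Z_1,\dots,Z_{2a-2}$, and assume \eqref{eq:induct} for the earlier stages. Then $\|Q\|_F\le C$ and $\|v_b^\top Q\|=\one\{b<a\}+O(1/\lambda)$ for all $b$.

Put $\zeta_i=\|g_i^\top Q\|$, with $g_i$ as in \eqref{eq:row} for $k=2a-1$. These variables are independent, with sub-Gaussian norm at most $C$. By \eqref{eq:row}, the argument of $\phi_j$ in \eqref{eq:construction} is within $C(1+\zeta_i)^2/\lambda$ of $\one\{\tau_i<a\}$. So \eqref{eq:phi} gives
\[
|w_i-\one\{\tau_i\ge a\}|\le C\lambda^{-j}(1+\zeta_i)^{4j}.
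\]
We have $\max_i\zeta_i\le n^{1/(100j)}$ w.o.p. By Hoeffding's inequality for the variables truncated at this level, we also have $\sum_i(1+\zeta_i)^{8j}\le Cn$ w.o.p.

Let $\Omega_0=\operatorname{diag}(\one\{\tau_i\ge a\})$. We have shown that w.o.p.
\[
\|\Omega\|\le n^{1/20},\qquad\|\Omega-\Omega_0\|_F\le C\lambda^{-r-1}\sqrt n .
\]
The entries of $v_b$ are at most $(np_b)^{-1/2}$ in absolute value, and $p_b\ge(2\lambda^2)^{-r}$. Together with \eqref{eq:typical}, this yields
\begin{equation}\label{eq:weights}
\|\Omega\|_F\le C\sqrt{np_a},\qquad
\max\Big\{1,\frac{\lambda_b}{\lambda_a}\Big\}\,\|(\Omega-\Omega_0)v_b\|\le\frac C\lambda\quad(1\le b\le r).
\end{equation}

\emph{Step 2: the resolvent.} Condition also on $Z_{2a-1}$. Write $T=N+AV^\top$, where
\[
N=\frac\sigma{\lambda_a}\Omega G_{2a},\qquad V=[v_1,\dots,v_r],\qquad
A=\Big[\frac{\lambda_1}{\lambda_a}\Omega v_1,\dots,\frac{\lambda_r}{\lambda_a}\Omega v_r\Big].
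\]
For $b<a$ we have $\Omega_0v_b=0$, and for $b>a$ we have $\lambda_b/\lambda_a\le\sqrt\rho$. So \eqref{eq:weights} gives $A=v_ae_a^\top+O(1/\lambda)$ in operator norm. Here $e_a$ is the $a$-th basis vector of $\R^r$.

Apply Lemma~\ref{lem:power} with $\eta=C\sqrt{p_a}$, to both $G_{2a}$ and $G_{2a}^\top$, and to each vector $y=\Omega v_b$. Note that $4\eta\sigma/\lambda_a\le C/\lambda$, and that
\[
v_b^\top(\Omega G_{2a})^k\Omega=\big((\Omega G_{2a}^\top)^k\Omega v_b\big)^\top .
\]
For $|z|\ge1/10$, the series $R(z)=(z-N)^{-1}=\sum_{k\ge0}N^kz^{-k-1}$ therefore converges w.o.p., and
\begin{equation}\label{eq:resolvent}
\|R(z)\|\le C\sqrt n,\qquad
R(z)A=\frac{v_ae_a^\top+O(1/\lambda)}z,\qquad
V^\top R(z)\Omega=\frac{V^\top\Omega_0+O(1/\lambda)}z .
\end{equation}

Suppose in addition that $|z-1|\ge1/10$. Then $I-e_ae_a^\top/z$ has an inverse of norm at most $11$. Since $V^\top R(z)A=(e_ae_a^\top+O(1/\lambda))/z$, we get
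\[
\big(I-V^\top R(z)A\big)^{-1}=\big(I-e_ae_a^\top/z\big)^{-1}+O(1/\lambda).
\]
By the Woodbury identity,
\begin{equation}\label{eq:woodbury}
(z-T)^{-1}=R(z)+R(z)A\big(I-V^\top R(z)A\big)^{-1}V^\top R(z).
\end{equation}
So the spectrum of $T$ lies in the open discs of radius $1/10$ around $0$ and $1$. On their boundaries, $\|(z-T)^{-1}\|\le C\sqrt n$.

\emph{Step 3: the spectral projector.} By \eqref{eq:phi}, $\phi_m$ is within $2^{-m}\le n^{-2}$ of $0$ on the first disc, and of $1$ on the second. Cauchy's formula gives
\[
P_a=\frac1{2\pi\mathrm i}\oint_{|z-1|=1/10}(z-T)^{-1}\Omega\,dz+\mathcal E,\qquad
\|\mathcal E\|_F\le\sqrt n\cdot Cn^{-2}\sqrt n\cdot n^{1/20}=o(1).
\]
The term $R(z)$ in \eqref{eq:woodbury} is holomorphic on the second disc, so it integrates to zero. By \eqref{eq:resolvent}, the remaining integrand is
\[
\frac{v_av_a^\top}{z(z-1)}+O(1/\lambda)
\]
in operator norm. The error term has rank at most $r+1$, so it is also $O(1/\lambda)$ in Frobenius norm. The residue at $z=1$ is $v_av_a^\top$, which proves \eqref{eq:induct}.

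\emph{Step 4: degree and mean squared error.} Let $d_a$ be the largest degree of an entry of $P_1,\dots,P_a$, as a polynomial in the entries of the $Z_k$, and let $d_0=0$. From \eqref{eq:construction}, $d_a\le C(1+d_{a-1})\log n$. Hence $d_r\le C(\log n)^r$.

The same recursion gives the deterministic bound
\[
\|P_r\|_F\le\big(n+\max_k\|Z_k\|_F\big)^{C(\log n)^r}.
\]
Therefore $\E\|P_r\|_F^4\le\exp((\log n)^{C})$. The event on which \eqref{eq:typical} or \eqref{eq:induct} fails has probability at most $\exp(-n^c)$. By Cauchy--Schwarz, it contributes $o(1)$ to the mean squared error. So
\[
\E\|P_r-v_rv_r^\top\|_F^2\le C/\lambda^2+o(1).
\]
The matrix $P_r$ is computed with $O(\log n)$ matrix products, which proves item 3.

Finally, each $Z_k$ is $Y$ plus noise independent of $Y$ and of the rows. Averaging $P_r$ over this noise gives a polynomial in $Y$ of degree at most $d_r$. By Jensen's inequality its error is no larger, which proves item 2.
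\end{proof}

\appendix
\section{Auxiliary results}

\begin{proposition}[Outlying eigenvector \cite{BGN}]\label{prop:bbp}
Fix $\lambda_1>1>\lambda_2>0$. Let $v_1,v_2$ be deterministic orthonormal vectors, and let $Y=\lambda_1v_1v_1^\top+\lambda_2v_2v_2^\top+X$ with $X\sim\GOE(n)$. Then, in probability, the two largest eigenvalues of $Y$ converge to $\lambda_1+1/\lambda_1$ and $2$, and
\[
\langle u_1(Y),v_1\rangle^2\to1-\lambda_1^{-2},\qquad\langle u_1(Y),v_2\rangle\to0 .
\]
\end{proposition}

\begin{proposition}[Davis--Kahan \cite{YWS}]\label{prop:dk}
Let $A$ and $A'$ be symmetric matrices. Suppose that the $k$-th largest eigenvalue of $A$ is simple and lies at distance at least $\gamma>0$ from the other eigenvalues. Then
\[
\min_\pm\|u_k(A')\pm u_k(A)\|\le2^{3/2}\|A'-A\|/\gamma .
\]
\end{proposition}

\begin{proposition}[Norm of a Gaussian matrix; see {\cite[Section 10]{HMT}}]\label{prop:gauss}
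Let $\Gamma$ be a $k\times\ell$ matrix with i.i.d.\ standard Gaussian entries, and let $A$ be a deterministic matrix with $k$ columns. For every $t\ge0$,
\[
\PP\Big(\|A\Gamma\|>\|A\|_F+\|A\|(\sqrt\ell+t)\Big)\le e^{-t^2/2}.
\]
\end{proposition}

\end{document}
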